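\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\dbar}{\bar\partial}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\E}{\mathbb E}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ve}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Morse inequalities for complex Hessian equations]{Morse inequalities for complex Hessian equations on closed K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove strong holomorphic Morse inequalities, in every degree, for the complex $k$-Hessian operator and for every branch of the deformed Hermitian--Yang--Mills operator. The classes may be transcendental, and the K\"ahler metric may vary in its class. The inequalities hold on projective manifolds, on K\"ahler manifolds of nonnegative Kodaira dimension or of dimension at most three, and, granting canonical nonvanishing, on all closed K\"ahler manifolds.
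\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a closed connected K\"ahler manifold of complex dimension $n\geq2$, and let $\chi$ be a smooth closed real $(1,1)$ form with eigenvalues $\lambda=(\lambda_1,\dots,\lambda_n)$ relative to $\omega$. We use the notation $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\dbar$ and $\chi_u=\chi+dd^cu$, and $S_k$ is the $k$-th elementary symmetric function. Two operators will be considered.
\begin{enumerate}
\item \emph{The complex $k$-Hessian operator} $\chi^k\wedge\omega^{n-k}$, $1\leq k\leq n$. At each point the polynomial $t\mapsto(\chi-t\omega)^k\wedge\omega^{n-k}$ has $k$ real roots, the \emph{G\aa rding eigenvalues} \cite{Garding}. The number of negative ones is the \emph{index}. Let $M(j)$ be the set where $\chi^k\wedge\omega^{n-k}\neq0$ and the index is $j$. Thus $M(0)$ is the set where $\chi$ lies in the $k$-positive cone $\Gamma^k_\omega$. Put
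\[
m_j(\chi,\omega)=\int_{M(j)}|\chi^k\wedge\omega^{n-k}|,\qquad
\cM_q(\chi,\omega)=\sum_{j\leq q}(-1)^{q-j}m_j(\chi,\omega).
\]
\item \emph{The phase operator} $\Theta(\chi,\omega)=\sum_i\arctan\lambda_i$. For $\vartheta\in\mathbb R$ and $j\in\mathbb Z$ put
\[
m^\vartheta_j(\chi,\omega)=\int_{\{\vartheta-j\pi<\Theta<\vartheta-(j-1)\pi\}}\big|\im\big(e^{-\sqrt{-1}\vartheta}(\omega+\sqrt{-1}\chi)^n\big)\big|,
\]
and let $\cM^\vartheta_q$ be the corresponding alternating sum.
\end{enumerate}

The theory of these operators starts from a pointwise positivity assumption on some representative of $[\chi]$. Sun \cite{Sun} showed that this cone condition already yields the $L^\infty$ estimate for Hessian and Hessian quotient equations; for solvability see also \cite{HMW,DK,Sze,CJY}. Criteria for the cone condition in terms of subvarieties were found in \cite{Chen,CNX,FLZZ}, among other works.

For $k=n$ there is a second source of positivity, which asks for no pointwise sign. Demailly's holomorphic Morse inequalities \cite{Dem} bound the cohomology of the powers of a line bundle by the integrals $m_j$ of an arbitrary curvature form. Boucksom, Demailly, P\u aun and Peternell \cite{BDPP} conjectured a transcendental version in degree one. Its weak form was proved by Witt Nystr\"om \cite{WN} and Tosatti \cite{Tos}, and its strong form was recently obtained by Liu, Ma, Marinescu and Qin \cite{LMMQ} under the hypothesis (S) below. When $k<n$ there is no Dolbeault complex attached to the operator, and the index depends on $\omega$. We show that the full set of Morse inequalities holds nonetheless.

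Following \cite{LMMQ}, a closed K\"ahler manifold $W$ has the \emph{support property} if the restriction map $H^2(W,\mathcal O)\to H^2(W\setminus D,\mathcal O)$ is zero for some effective divisor $D$. We say that $M$ \emph{satisfies} (S) if it is the image of such a $W$ under a holomorphic map. Projective manifolds satisfy (S), since the complement of an ample divisor is Stein. By \cite[\S0.2, Proposition 3.1 and Lemma 4.1]{LMMQ}, so does every $M$ whose maximal rationally connected quotient has a smooth base $B$ with $\dim B\leq 3$, or with $c_1(K_B)$ represented by an effective $\mathbb R$-divisor. This covers $n\leq3$ and $\kappa(M)\geq0$. It covers all $M$ if $c_1(K_B)$ is so represented for every non-uniruled closed K\"ahler manifold $B$. This is Hypothesis (NV) of \cite{LMMQ}, which is deduced there from results announced by OpenAI.

\begin{theorem}\label{main}
Let $M$ satisfy {\rm(S)} and let $1\leq k\leq n$. Let $\omega,\omega'$ be cohomologous K\"ahler forms, and let $\chi,\chi'$ be cohomologous smooth closed real $(1,1)$ forms. Then for every integer $q$,
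\begin{equation}\label{morse}
\cM_q(\chi,\omega)+\cM_{q-1}(\chi',\omega')\geq0 .
\end{equation}
Consequently there are numbers $b_0,\dots,b_k\geq0$, depending only on $k$, $[\chi]$ and $[\omega]$, such that all representatives satisfy
\[
m_q\geq b_q,\qquad \cM_q\geq\sum_{j\leq q}(-1)^{q-j}b_j\qquad(0\leq q\leq k),
\]
with equality in the second inequality for $q=k$.
\end{theorem}

\begin{remark}
The second assertion follows from the first on setting $b_q=\inf\cM_q+\inf\cM_{q-1}$, the infima being taken over all pairs of representatives. We do not identify $b_q$ with the dimension of a cohomology group. For $k=n$, inequality \eqref{morse} is due to Demailly when $[\chi]$ is rational, and to \cite{LMMQ} when $q=1$. We know of no earlier Morse inequalities in all degrees for $k<n$, even for rational classes and $\omega=\omega'$.
\end{remark}

The case $q=1$ gives an integral criterion for the weak form of the cone condition. A real $(1,1)$ current $T$ is called \emph{$k$-positive} if $T\wedge\Omega\geq0$ for every smooth $(n-1,n-1)$ form $\Omega$ which pairs nonnegatively with $\Gamma^k_\omega$.

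\begin{corollary}\label{criterion}
Let $M$ satisfy {\rm(S)} and let $2\leq k\leq n$. If
\[
\int_{M(0)\cup M(1)}\chi^k\wedge\omega^{n-k}>0,
\]
then $[\chi]$ contains a closed current $T$ such that $T-\ve\omega$ is $k$-positive for some $\ve>0$.
\end{corollary}

For the deformed Hermitian--Yang--Mills equation $\Theta=\Theta_0$, integration determines $\Theta_0$ only modulo $2\pi$. With $\omega$ fixed, the maximum principle determines $\Theta_0$ itself, but this argument does not allow $\omega$ to vary. See \cite{CXY} for the problem of lifting the angle cohomologically.

\begin{corollary}\label{phase}
In the setting of Theorem \ref{main}, $\cM^\vartheta_q(\chi,\omega)+\cM^\vartheta_{q-1}(\chi',\omega')\geq0$ for all $\vartheta$ and $q$. If $\Theta(\chi,\omega)$ is a constant $\Theta_0$, then
\[
\min_M\Theta(\chi',\omega')\leq\Theta_0\leq\max_M\Theta(\chi',\omega').
\]
In particular the lifted phase of a solution, subcritical or not, depends only on $[\chi]$ and $[\omega]$.
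\end{corollary}

The theorem also has a local consequence. For a real symmetric or Hermitian $n\times n$ matrix $A$, let $G_j(A)=|S_k(A)|$ if $A$ has index $j$, and $G_j(A)=0$ otherwise.

\begin{corollary}\label{quasi}
Each of the functions $G=G_q$ and $G=\sum_{j\leq q}(-1)^{q-j}G_j$ is quasiconvex:
\[
\int_U G(A+D^2u)\geq G(A)\,|U|
\]
for $A$ real symmetric, $U\subset\mathbb R^n$ bounded and open, and $u\in C_c^\infty(U)$. The same holds in $\mathbb C^n$ for Hermitian $A$ and the complex Hessian.
\end{corollary}

For real matrices, the quasiconvexity of $G_q$ is due to \v Sver\'ak \cite{Sve} when $k=n$, and to Faraco and Zhong \cite{FZ} when $q=0$.

\begin{remark}
Let $E$ be an elliptic curve with a flat form $\omega_E$, and let $c>0$. Theorem \ref{main} for the forms $\chi-c\,\omega_E$ and $\omega+\omega_E$ on $M\times E$ gives the Morse inequalities for $S_k-cS_{k-1}$. The set of index zero is then $\{\chi\in\Gamma^k_\omega,\ S_k/S_{k-1}>c\}$. So the $(k,k-1)$-quotient equation, and in particular the $J$-equation, is included.
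\end{remark}

The idea of the proof is as follows. At each point there are $k$-planes on which the eigenvalues of $\chi$ are exactly its G\aa rding eigenvalues. We arrange that complete intersections of $n-k$ almost holomorphic hypersurfaces in a multiple of $[\omega]$ are mostly tangent to such planes. The hypersurfaces chosen for $(\chi,\omega)$ and for $(\chi',\omega')$ are joined by pencils. Adding to $\chi$ large multiples of rank one forms pulled back by these pencils turns the Hessian integrals into Monge--Amp\`ere integrals, to which a local form of Demailly's inequalities applies.

\section{The inequalities for the Monge--Amp\`ere operator}

For a real $(1,1)$ form $B$ on a complex vector space of dimension $m$, let $F_j(B)$ be the volume element $|B^m|$ if $B$ has exactly $j$ negative eigenvalues, and zero otherwise. It is locally Lipschitz in $B$ and homogeneous of degree $m$.

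We use Demailly's spectral theorem \cite{Dem}; see also \cite[\S3.2]{MM}. Let $\Omega$ be a smoothly bounded, relatively compact open set in a Hermitian $n$-fold, and let $(L,h)$ be a Hermitian holomorphic line bundle near $\overline\Omega$. Let $\nu^j_l(\ve,\Omega,h)$ count the Dirichlet eigenvalues $\leq\ve l$ of the $\dbar$-Laplacian on $L^l$-valued $(0,j)$ forms on $\Omega$. Then the upper and lower limits of $n!\,l^{-n}\nu^j_l(\ve,\Omega,h)$ as $l\to\infty$ both tend to $\int_\Omega F_j(c_1(L,h))$ as $\ve\to0$.

The comparison of two weights whose difference is nonnegative and vanishes near a bad set is taken from \cite{LMMQ}. A mapping cone makes it work in every degree.

\begin{lemma}\label{local}
Let $Y$ be a complex $n$-fold and $\alpha$ a smooth real $(1,1)$ form which, on each relatively compact open set, is a uniform limit of positive multiples of Chern forms of Hermitian holomorphic line bundles. Let $0\leq\psi\in C_c^\infty(Y)$. Let $Z_0$ and $Z$ be compact sets with $Z_0\subset\{\psi>0\}$ and $\supp\psi\subset Z$. Then
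\[
\sum_{j\leq q}(-1)^{q-j}\int_{Z_0}\big(F_j(\alpha)+F_{j-1}(\alpha_\psi)\big)\geq-\int_{Z\setminus Z_0}\big(|\alpha^n|+|\alpha_\psi^n|\big).
\]
\end{lemma}

\begin{proof}
By continuity and homogeneity we may assume that $\alpha=c_1(L,h)$ near $Z$. Put $h'=he^{-\psi}$. Choose smoothly bounded open sets $\Omega'\Subset\{\psi>0\}$ and $\Omega\supset Z$, with $\Omega$ close to $Z$. Let $H^j$ and $H'^j$ be the spaces of $L^l$-valued $(0,j)$ forms on $\Omega$ that are square integrable for $h$ and $h'$ respectively, and take the maximal closed extension of $\dbar$. The identity $\iota:H^j\to H'^j$ is invertible and has norm at most one. With $\mu=2\sqrt{\ve l}$, define
\[
C^j=H^j\oplus H'^{j-1},\qquad \fd(a,b)=(\dbar a,\ \mu\iota a-\dbar b).
\]
This is an exact complex, because $\fd(a,b)=0$ implies $(a,b)=\fd(\mu^{-1}\iota^{-1}b,0)$.

Let $Q(x)=\|\fd x\|^2+\|\fd^*x\|^2$, and let $Q_0$ be the same form with $\mu=0$. Then $|\sqrt{Q(x)}-\sqrt{Q_0(x)}|\leq\mu\|x\|$. If $x$ vanishes near $\supp\psi$, the cross terms cancel and $Q(x)=Q_0(x)+\mu^2\|x\|^2$. Let $E^j\subset C^j$ be the spectral subspace of $Q$ for $[0,\ve l]$.

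Choose smooth functions with $\zeta_1^2+\zeta_2^2=1$, such that $\zeta_1\in C_c^\infty(\Omega)$ equals one near $Z$. For $x\in E^j$ and $l$ large,
\[
Q(\zeta_1x)+4\ve l\|\zeta_2x\|^2\leq Q(\zeta_1x)+Q(\zeta_2x)\leq Q(x)+C\|x\|^2\leq2\ve l\|x\|^2 .
\]
Hence $\|\zeta_1x\|^2\geq\frac12\|x\|^2$ and $Q_0(\zeta_1x)\leq16\ve l\|\zeta_1x\|^2$. By the min-max principle,
\[
\dim E^j\leq\nu^j_l(16\ve,\Omega,h)+\nu_l^{j-1}(16\ve,\Omega,h').
\]
On forms supported in $\overline{\Omega'}$, the norms of $\mu\iota$ and $\mu\iota^*$ tend to zero as $l\to\infty$. So for $l$ large,
\[
\dim E^j\geq\nu^j_l(\ve/2,\Omega',h)+\nu_l^{j-1}(\ve/2,\Omega',h').
\]
The spectral projections commute with $\fd$. Therefore $E^\bullet$ is a finite dimensional exact complex, and $\sum_{j\leq q}(-1)^{q-j}\dim E^j\geq0$. Let $l\to\infty$ and $\ve\to0$, and then let $\Omega'$ increase to $\{\psi>0\}$ and $\Omega$ decrease to $Z$.
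\end{proof}

The next lemma is pointwise. We write $r=n-k$ and $T_I=\bigwedge_{i\in I}T_i$.

\begin{lemma}\label{rankone}
Let $-A\omega\leq B\leq A\omega$, and let $T_1,\dots,T_r$ be semipositive $(1,1)$ forms of rank at most one. Put $P=\bigcap_i\ker T_i$. Then
\[
\sum_j\Big|F_j\Big(B+\sum_iT_i\Big)-\frac{n!}{k!}\,T_1\wedge\dots\wedge T_r\wedge F_j(B|_P)\Big|\leq C(n,A)\sum_{|I|<r}T_I\wedge\omega^{n-|I|},
\]
where the subtracted term is zero if $T_1\wedge\dots\wedge T_r=0$.
\end{lemma}

\begin{proof}
For one form $T$, write $(B+T)^n=a+b$ with $a=B^n$ and $b=nT\wedge B^{n-1}$. If $b\neq0$ and $a+b$ has the sign of $b$, then by interlacing $B+T$ and $B|_{\ker T}$ have the same number of negative eigenvalues. In all other cases $|b|\leq|a|$ and $|a+b|\leq|a|$. Thus
\[
\sum_j\big|F_j(B+T)-nT\wedge F_j(B|_{\ker T})\big|\leq2|B^n|.
\]
Apply this to $T_1$ and $B+\sum_{i\geq2}T_i$, then on $\ker T_1$ to $T_2$, and so on. The error at the $i$-th step is at most a constant times $T_1\wedge\dots\wedge T_{i-1}\wedge(A\omega+\sum_{m>i}T_m)^{n-i+1}$, which does not contain $T_i$.
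\end{proof}

\section{The construction of adapted K\"ahler forms}

In this section an inequality between forms of bidegree $(j,j)$ means that the difference is strongly positive, unless the forms are restricted to a plane. Let $\beta$ be the standard K\"ahler form of $\mathbb C^n$, and write $e_\xi=\sqrt{-1}\,\xi\wedge\bar\xi$ for a $(1,0)$ covector $\xi$. We use corrugations in the manner of Nash \cite{Nash}; compare the currents supported on null sets in \cite{Tos}.

\begin{lemma}\label{corrugation}
Let $\xi_1,\dots,\xi_m$ be orthonormal constant covectors, $O\subset\mathbb C^n$ open, $0\leq\rho\in C_c(O)$ and $\eta>0$. There are $\phi\in C_c^\infty(O)$ and continuous functions $\rho_a\geq0$, with pairwise disjoint supports in $\supp\rho$, such that
\[
\beta+dd^c\phi>0,\qquad \rho\,(\beta+dd^c\phi)\geq\sum_a\rho_ae_{\xi_a},\qquad\int\rho_a\geq(1-\eta)\int\rho .
\]
\end{lemma}

\begin{proof}
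Write $\xi_a=dz_a$ with $z_a$ linear, and let $x_a=\operatorname{Re}z_a$. Fix a small $\eta'>0$. Choose smooth $1$-periodic functions $b\geq0$ and $0\leq\tilde b\leq1$ with disjoint supports, such that $b$ has mean $1$ and $\tilde b$ has mean at least $1-\eta'$. Let $g$ be periodic with $g''=8\pi(b-1)$. Let $\zeta\in C_c^\infty(O)$ satisfy $0\leq\zeta\leq1$ and equal one on $\supp\rho$. For $\phi=(1-\eta')h^2\zeta\sum_ag(x_a/h)$ we have
\[
dd^c\phi=(1-\eta')\zeta\sum_a\big(b(x_a/h)-1\big)e_{\xi_a}+O(h).
\]
Since $\sum_a e_{\xi_a}\leq\beta$, the first two assertions hold for small $h$ with
\[
\rho_a=(1-\eta')\rho\,b(x_a/h)\prod_{c\neq a}\tilde b(x_c/h).
\]
These functions have disjoint supports, and $\lim_{h\to0}\int\rho_a\geq(1-\eta')^m\int\rho$.
\end{proof}

\begin{lemma}\label{adapted}
Given $(\chi,\omega)$ and $\ve>0$, there are K\"ahler forms $\omega_1,\dots,\omega_r\in[\omega]$ and continuous real $(k,k)$ forms $\Xi_j^\pm$ such that
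\begin{equation}\label{sandwich}
\Xi_j^-|_P\leq F_j(\chi|_P)\leq\Xi^+_j|_P
\end{equation}
for every complex $k$-plane $P$ tangent to $M$, and
\begin{equation}\label{value}
\Big|\int_M\Xi_j^\pm\wedge\omega_1\wedge\dots\wedge\omega_r-m_j(\chi,\omega)\Big|\leq\ve .
\end{equation}
\end{lemma}

\begin{proof}
We first recall a classical fact \cite{Davis}. Let $A$ be a Hermitian $m\times m$ matrix with eigenvalues $\mu_i$ and characteristic polynomial $f$. If a unit vector $v$ has coordinates $v_i$ in an orthonormal eigenbasis, the compression of $A$ to $v^\perp$ has characteristic polynomial $\sum_i|v_i|^2\prod_{j\neq i}(t-\mu_j)$. This equals $f'/m$ for each vector of the discrete Fourier transform of the eigenbasis, and these vectors form an orthonormal basis.

Iterate this for a constant form $A$ on $(\mathbb C^n,\beta)$. We get a tree of orthonormal systems $w=(\xi_1,\dots,\xi_j)$ of covectors, $j\leq r$. For $j<r$, each $w$ has $n-j$ successors, whose last covectors complete $w$ to an orthonormal basis. There are $n!/k!$ systems of length $r$. For each of them, the eigenvalues of $A$ on $P_w=\bigcap_{\xi\in w}\ker\xi$ are the roots of $f^{(r)}$, which are the G\aa rding eigenvalues of $A$. Their product is $A^k\wedge\beta^{n-k}/\beta^n$. Put $e_w=\bigwedge_{\xi\in w}e_\xi$.

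Define $a_j$ by $a_j\omega^n=\mathbf 1_{M(j)}|\chi^k\wedge\omega^{n-k}|$. It is a continuous function. Let $\eta>0$ be small; the constants $C$ below are independent of $\eta$. Choose finitely many disjoint coordinate balls $B$, covering all but $\eta$ of the volume, such that on each of them
\[
(1-\eta)\beta\leq\omega\leq(1+\eta)\beta,\qquad-\eta\beta\leq\chi-A\leq\eta\beta,\qquad\operatorname{osc}a_j\leq\eta .
\]
Here $\beta$ and $A$ are the values of $\omega$ and $\chi$ at the center.

In each ball start with $\rho_\emptyset\in C_c(B)$, $0\leq\rho_\emptyset\leq1$, of mean at least $1-\eta$. Suppose that functions $\rho_w$ with disjoint supports have been defined for $|w|=j<r$. Apply Lemma \ref{corrugation} in disjoint neighborhoods of these supports in $B$, using the last covectors of the successors of $w$. Let $\phi_{j+1}$ be the sum of the resulting potentials. By induction,
\[
\bigwedge_{i=1}^r(\beta+dd^c\phi_i)\geq\sum_{|w|=r}\rho_we_w,\qquad\int\sum_{|w|=r}\rho_we_w\wedge\beta^k\geq(1-\eta)^{r+1}\int_B\beta^n .
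\]
Set $\omega_i=\omega+(1-\eta)dd^c\phi_i$ in each ball, and $\omega_i=\omega$ elsewhere. These forms are K\"ahler, since $\omega_i\geq(1-\eta)(\beta+dd^c\phi_i)$ in $B$. Let $\Phi=\omega_1\wedge\dots\wedge\omega_r$ and $\Psi=(1-\eta)^r\sum\rho_we_w$, where from now on $w$ runs over the systems of length $r$ in all the balls. By Stokes' theorem $\int_B\Phi\wedge\omega^k=\int_B\omega^n$. Therefore
\begin{equation}\label{remainder}
\Phi\geq\Psi,\qquad\int_M(\Phi-\Psi)\wedge\omega^k\leq C\eta,\qquad\Big|\int_Ma_j\omega^k\wedge\Phi-m_j\Big|\leq C\eta .
\end{equation}

Choose continuous cutoff functions $\zeta_w$ with disjoint supports in the corresponding balls, equal to one on $\supp\rho_w$, and put
\[
\Xi=\sum_w\zeta_w\sum_{\xi\in w}e_\xi\wedge\beta^{k-1}+\Big(1-\sum_w\zeta_w\Big)\omega^k .
\]
Then $\Psi\wedge\Xi=0$, and $0\leq\Xi|_P\leq C\omega^k|_P$ for all $P$. So $\int_M\Phi\wedge\Xi\leq C\eta$ by \eqref{remainder}. The restriction of $\sum_{\xi\in w}e_\xi\wedge\beta^{k-1}$ to $P$ is comparable to $\operatorname{dist}(P,P_w)^2\beta^k|_P$. On $\supp\zeta_w$,
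\[
\Big|\frac{F_j(\chi|_P)}{\omega^k|_P}-a_j\Big|\leq C\eta+C\operatorname{dist}(P,P_w)\leq C\sqrt\eta+\frac C{\sqrt\eta}\operatorname{dist}(P,P_w)^2,
\]
and the left side is bounded everywhere. Hence $\Xi_j^\pm=a_j\omega^k\pm C(\eta^{1/2}\omega^k+\eta^{-1/2}\Xi)$ satisfies \eqref{sandwich}, and the left side of \eqref{value} is at most $C\sqrt\eta$.
\end{proof}

\section{The construction of almost holomorphic sections}

In this section $M$ has the support property with respect to $D$. Fix $\ell=\log|s_D|^2\leq0$, where $s_D$ defines $D$. On $M\setminus D$ we have $dd^c\ell=-\gamma$, where $\gamma$ is a smooth form on $M$. The first lemma is \cite[Proposition 2.7]{LMMQ}, and the use of Diophantine approximation goes back to \cite{Laeng}.

\begin{lemma}\label{bundles}
Let $\theta$ be a closed real $(1,1)$ form and $\cN$ a neighborhood of $D$. For a sequence of integers $p\to\infty$ there are Hermitian line bundles $H_p$ with unitary connections, such that $c_1(H_p)-p\theta\to0$ in $C^\infty(M)$ and the $(0,2)$ part of the Chern form $c_1(H_p)$ is supported in $\cN$. In particular $H_p$ is holomorphic off $\overline\cN$.
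\end{lemma}

\begin{proof}
Let $\gamma_i$ be closed real forms representing an integral basis of $H^2(M,\mathbb R)$. On $M\setminus D$ we can write $\gamma_i^{0,2}=\dbar a_i$. Subtracting $d(\zeta(a_i+\bar a_i))$ for a suitable cutoff $\zeta$, we may assume that $\gamma_i^{0,2}$ is supported in $\cN$. Write $[\theta]=\sum c_i[\gamma_i]$. By Dirichlet's theorem there are $p\to\infty$ and integers $n_i=n_i(p)$ with $n_i-pc_i\to0$. The form $p\theta+\sum(n_i-pc_i)\gamma_i$ has integral class, so it is a Chern form.
\end{proof}

\begin{lemma}\label{sections}
Let $V\Subset M\setminus D$ be open, and let $\overline V$ be covered by finitely many coordinate balls $B_a\Subset B'_a\Subset M\setminus D$. Let $\mathcal G$ be a finite set of smooth functions $g\leq-1$ with $\omega_g>0$, and let $C_1$ be a large constant. For a sequence $p\to\infty$ there are Hermitian holomorphic line bundles $H_p$ on $\bigcup B_a'$, with $\omega^{(p)}:=c_1(H_p)/p\to\omega$ smoothly, which have the following property.

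For each $g\in\mathcal G$ there are smooth sections $s_1,\dots,s_J$ on $V$ and holomorphic sections $s_1^a,\dots,s_J^a$ on $B_a$, with $J\geq2$ and $\log J=o(p)$, such that $\frac1p\log\sum_j|s_j|^2\to g$ uniformly on $V$ and, for $m\leq2$,
\[
\sum_j|\nabla^ms_j|^2\leq1\ \text{ on }V,\qquad\sum_j|\nabla^m(s_j-s^a_j)|^2\leq e^{-C_1p}\ \text{ on }V\cap B_a .
\]
\end{lemma}

\begin{proof}
Fix $C_2=C_1+3$ and a small $\delta>0$. Let $\varsigma$ be a smooth convex function with $\varsigma(t)=0$ for $t\leq-1$ and $\varsigma(t)=t$ for $t\geq1$. Put
\[
g_0=g-C_2,\qquad g_1=g_0+\varsigma(\delta\ell+C_2)\geq g_0 .
\]
For small $\delta$, the form $\omega_{g_1}$ is K\"ahler and $g_1=g+\delta\ell$ on $\bigcup B_a'$. Also $g_1=g_0$ on $\cN=\{\delta\ell+C_2<-1\}$. Apply Lemma \ref{bundles} to $\omega$ and $\cN$. Write $\|\cdot\|_i$ for the $L^2$ norm with weight $e^{-pg_i}$, so that $\|\cdot\|_1\leq\|\cdot\|_0$.

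The $(0,1)$ part of the connection satisfies $\dbar^2=\kappa\wedge\cdot$, where $\dbar\kappa=0$, $\kappa\to0$ and $\supp\kappa\subset\cN$. On pairs consisting of an $H_p$-valued $(0,j)$ form $a$ and $(0,j-1)$ form $b$, define
\[
\fd(a,b)=(\dbar a-\kappa\wedge b,\ a-\dbar b),\qquad\|(a,b)\|^2=\|a\|_0^2+\|b\|_1^2 .
\]
Then $\fd^2=0$, and this is an elliptic complex. Since the two weights agree on $\supp\kappa$, the off-diagonal terms of $\fd$ are bounded uniformly in $p$. The Bochner--Kodaira inequality involves only the $(1,1)$ part of the curvature, and it gives $\fd\fd^*+\fd^*\fd\geq cp$ in degree $j=2$, for some $c>0$ and large $p$. So each $\fd$-closed $z$ of degree two can be written $z=\fd y$ with $y$ smooth and $\|y\|\leq\|z\|$.

Let $x\in\overline V$. Near $x$ there is a holomorphic frame $e$ with $|e|^2e^{-pg_1}\leq e^{-cp|\cdot-x|^2}$, with equality at $x$. Let $\sigma_0$ be $e$ times a cutoff of fixed small radius. Then $z=\fd(0,\sigma_0)=(0,-\dbar\sigma_0)$ has norm at most $e^{-c'p}$ for some $c'>0$. Put $(a,\sigma)=(0,\sigma_0)-y$. This pair is $\fd$-closed, so $a=\dbar\sigma$ and
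\[
\|\dbar\sigma\|_0+\|\sigma-\sigma_0\|_1\leq2e^{-c'p}.
\]
By H\"ormander's estimate there are holomorphic sections $s^a$ on $B_a'$ with $\|\sigma-s^a\|_{0}\leq Ce^{-c'p}$ there. Cauchy estimates on balls of radius $1/p$ give, for $m\leq2$,
\[
|\nabla^ms^a|^2\leq p^Ce^{pg_1}\ \text{ on }B_a,\qquad|\nabla^m(s^a-s^b)|^2\leq p^Ce^{pg_0}\ \text{ on }B_a\cap B_b .
\]
They also give $|s^a(x)|^2\geq\frac12e^{pg_1(x)}$ if $x\in B_a$. Glue the $s^a$ by a fixed partition of unity to obtain a section $s$ on $V$. Then $|s|^2\geq\frac14e^{pg_1}$ within distance $p^{-C}$ of $x$.

Let $x$ run through a $p^{-C}$-dense subset of $\overline V$ of polynomial cardinality. The resulting sections have all the required properties, except that the limit is $g+\delta\ell$. Let $\delta\to0$ and take a diagonal sequence.
\end{proof}

\section{The inequalities for complex Hessian operators}

\begin{lemma}\label{supportcase}
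Inequality \eqref{morse} holds if $M$ has the support property.
\end{lemma}

\begin{proof}
Write $\chi'=\chi+dd^cf$ and fix $\ve>0$. Apply Lemma \ref{adapted} to $(\chi,\omega)$ and to $(\chi',\omega')$. This gives K\"ahler forms
\[
\omega_i=\omega+dd^cg_i,\qquad\omega_i'=\omega+dd^cg_i'\qquad(1\leq i\leq r),
\]
and forms $\Xi_j^\pm$, $\Xi_j'^\pm$. We normalize $g_i,g_i'\leq-1$ and take $c\geq1+\max_i\sup|g_i-g_i'|$. If $r=0$, everything below that involves the index $i$ is absent.

Fix an integer $\Lambda\geq1$ and a small $\delta>0$. Put
\[
c_\Lambda=2+\sup|f|+\Lambda rc,\qquad L=2c_\Lambda/\delta,\qquad K=\{\ell\geq-L-1\}.
\]
Apply Lemma \ref{sections} to an open set $V\supset K$ and to the functions $g_i,g_i'$, with $C_1$ large compared with $L+c$. Constants $C$ may depend on $\ve$, but not on $\Lambda$, $\delta$ or $p$.

\emph{Step 1. Random pencils.} As in \cite{SZ}, we take random combinations of sections. Let $S_i=\sum_j\xi_js_j$ be formed from the family belonging to $g_i$, with $\xi$ uniform on the unit sphere of $\mathbb C^J$. Define $S_i'$ from $g_i'$ in the same way. All $2r$ choices are independent. Put
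\begin{gather*}
\varphi_i=\tfrac1p\log\big(|S_i|^2+e^{-cp}|S_i'|^2\big),\qquad\varphi_i'=\tfrac1p\log\big(e^{-cp}|S_i|^2+|S'_i|^2\big),\\
R_i=\omega^{(p)}+dd^c\varphi_i,\qquad R_i'=\omega^{(p)}+dd^c\varphi_i' .
\end{gather*}
For large $p$ we have $\varphi_i\leq0$ and $|\varphi_i-\varphi_i'|\leq c$. The closed forms $R_i,R_i'$ are smooth on the open set $Y\subset V$ where no pair $S_i,S_i'$ vanishes simultaneously. Define
\[
\tau=\ell+\sum_i\varphi_i,\qquad Z=\{\tau\geq-L\},\qquad Z_0=\{\tau\geq-1/\delta\}.
\]
Then $Z_0\subset Z$ are compact subsets of $Y\cap\{\ell\geq-L\}$.

A superscript $a$ will denote the same objects formed from the holomorphic sections $s_j^a$ on $B_a$. Off the common zeros of the two sections, $R_i^a$ and $R_i'^a$ are pullbacks of positive forms on $\mathbb P^1$ by $[S_i^a:S_i'^a]$. They are therefore semipositive of rank at most one, they have the same kernel, and $R_i^a\wedge R_i'^a=0$. Moreover
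\begin{equation}\label{crude}
R_i^a+R_i'^a\leq\frac{Ce^{cp}}{|S_i^a||S_i'^a|}\,\omega .
\end{equation}

On $Z$ we have $|S_i|^2+|S_i'|^2\geq e^{-Lp}$. So the derivatives of $\varphi_i,\varphi_i'$ of order at most two are bounded there by $e^{C(L+c)p}$. They differ from those of $\varphi_i^a,\varphi_i'^a$ by at most $e^{(C(L+c)-C_1/2)p}$. With $C_1$ large, replacing $R_i,R_i'$ by $R_i^a,R_i'^a$ on $Z\cap B_a$ changes each top degree expression below by $O(e^{-p})$, uniformly in the random choices. We make this replacement without comment whenever we use positivity or rank. For integration by parts we use the original closed forms.

\emph{Step 2. Expected values.} Let $I\subset\{1,\dots,r\}$. For $i\in I$, let $(T_i,\varpi_i)$ be either $(R_i,\omega_i)$ or $(R_i',\omega_i')$. Put $v(\delta)=\int_{\{\ell\leq-1/(2\delta)\}}\omega^n$, which tends to zero with $\delta$. We claim that for small $\delta$ and every continuous form $\Xi$ on $M$ of complementary bidegree,
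\begin{gather}
\limsup_{p\to\infty}\E\int_{Z\setminus Z_0}T_I\wedge\omega^{n-|I|}\leq Cv(\delta),\label{neck}\\
\limsup_{p\to\infty}\Big|\E\int_{Z_0}T_I\wedge\Xi-\int_M\varpi_I\wedge\Xi\Big|\leq C\sup|\Xi|\,v(\delta).\label{bulk}
\end{gather}

At a point of $V\cap B_a$, the value of $S_i^a$ has the law of $(\sum_j|s^a_j|^2)^{1/2}\xi_1$. The density of $\xi_1$ is at most $J$, and $\E\log|\xi_1|^2=O(\log J)$. It follows that $\E\varphi_i^a\to g_i$ and $\E\varphi_i'^a\to g_i'$ uniformly. It also follows that
\begin{equation}\label{smallball}
\E\,|S_i^a|^{-1}\leq e^{Cp},\qquad\E\big(\mathbf 1_{\{|S_i^a|\leq t\}}|S_i^a|^{-1}\big)\leq e^{Cp}t,
\end{equation}
and likewise for $S_i'^a$.

The bound \eqref{crude} persists if a positive constant is added inside the logarithms, after enlarging its right side by a factor $e^{Cp}$. By \eqref{smallball} and dominated convergence, $\E R_i^a$ is thus a closed positive form with bounded coefficients, equal to $\omega^{(p)}+dd^c\E\varphi_i^a$. The same holds for $R_i'^a$. By independence $\E T_I^a=\bigwedge_{i\in I}\E T_i^a$. The convergence theorem of Bedford and Taylor \cite{BT} for uniformly convergent potentials now gives
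\begin{equation}\label{weak}
\E T_I^a\to\varpi_I\quad\text{weakly on }V\cap B_a .
\end{equation}

At a point of $K\setminus Z_0$, either $\ell\leq-1/(2\delta)$, or $\varphi_i\leq-1/(2r\delta)$ for some $i$. By \eqref{weak}, the first set contributes at most $Cv(\delta)+o(1)$ to the expected mass of $\sum_a\zeta_aT_I^a$, where $(\zeta_a)$ is a partition of unity subordinate to the balls. On the second set $|S_i^a|\leq2e^{-p/(4r\delta)}$. By \eqref{crude} and \eqref{smallball} its contribution is at most $e^{Cp-p/(4r\delta)}$ times a constant, and this tends to zero when $\delta$ is small. This proves \eqref{neck}. For \eqref{bulk}, test \eqref{weak} against $\Xi$ times a cutoff which is supported in $K$ and equals one on $\{\ell\geq-L\}$, and remove the part over $K\setminus Z_0$ just estimated.

\emph{Step 3. The two weights.} Let $\Upsilon$ be a smooth convex function which vanishes exactly on $(-\infty,0]$ and has $\Upsilon'=1$ on $[1,\infty)$. On $Y$ define
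\[
F=f+\Lambda\sum_i(\varphi_i'-\varphi_i)+c_\Lambda,\qquad\psi=\Upsilon(F+\delta\tau),\qquad\alpha=\chi+\Lambda\sum_iR_i .
\]
Since $2\leq F\leq2c_\Lambda$, we have $\supp\psi\subset Z$ and $F+\delta\tau\geq1$ on $Z_0$. In particular,
\begin{equation}\label{onZ0}
\alpha_\psi=\chi'-\delta(\gamma+r\omega^{(p)})+\sum_i(\Lambda R_i'+\delta R_i)\qquad\text{on }Z_0 .
\end{equation}
The form $\alpha$ differs from $\chi+\Lambda r\,c_1(H_p)/p$ by $dd^c$ of a smooth function on $Y$. By Lemma \ref{bundles} applied to $\chi$, it satisfies the hypothesis of Lemma \ref{local}. Hence, for every random choice,
\begin{equation}\label{key}
\sum_{j\leq q}(-1)^{q-j}\int_{Z_0}\big(F_j(\alpha)+F_{j-1}(\alpha_\psi)\big)\geq-\int_{Z\setminus Z_0}\big(|\alpha^n|+|\alpha_\psi^n|\big).
\end{equation}

\emph{Step 4. The right side of \eqref{key}.} Let $Q=A\omega+2\Lambda\sum_i(R_i+R_i')$, with $A$ a large fixed constant. Write
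\[
\alpha_\psi=\tilde\alpha+\Sigma,\qquad\tilde\alpha=\alpha+\Upsilon'\,dd^c(F+\delta\tau),
\]
where $\Sigma$ is the term containing $\Upsilon''$. It is semipositive of rank at most one. Each of $\alpha$, $\tilde\alpha$, $dd^cF$ and $dd^c\tau$ lies between $-Q$ and $Q$. Therefore
\[
|\alpha^n|+|\alpha_\psi^n|\leq2Q^n+n\,\Sigma\wedge Q^{n-1}.
\]
Since $Q$ is closed and $\psi$ has compact support in $Y$, Stokes' theorem gives
\begin{align*}
\int_Z\Sigma\wedge Q^{n-1}&=-\int_Z\Upsilon'\,dd^c(F+\delta\tau)\wedge Q^{n-1}\\
&\leq-\int_{Z_0}dd^cF\wedge Q^{n-1}+\int_{Z\setminus Z_0}Q^n+\delta\int_ZQ^n+o(1).
\end{align*}
Expand these products. Terms in which an index $i$ is repeated vanish, so \eqref{neck} and \eqref{bulk} apply to all the others. In the integral containing $dd^cF$, the limiting terms are multiples of
\[
\int_Mdd^cf\wedge\varpi_I\wedge\omega^{n-|I|-1}\quad\text{and}\quad\int_M(\omega_i'-\omega_i)\wedge\varpi_I\wedge\omega^{n-|I|-1}\quad(i\notin I),
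\]
and these are zero. We conclude that
\begin{equation}\label{right}
\limsup_{p\to\infty}\E\int_{Z\setminus Z_0}\big(|\alpha^n|+|\alpha_\psi^n|\big)\leq C\Lambda^r\big(v(\delta)+\delta\big).
\end{equation}

\emph{Step 5. The left side of \eqref{key}.} Apply Lemma \ref{rankone} to $\alpha$ with $T_i=\Lambda R_i$. By \eqref{bulk}, its error term has expected integral at most $C\Lambda^{r-1}$ for large $p$. By \eqref{sandwich}, its main term lies between the two forms $\frac{n!}{k!}\Lambda^rR_1\wedge\dots\wedge R_r\wedge\Xi_j^\pm$. Thus \eqref{bulk} and \eqref{value} give
\begin{equation}\label{left}
\limsup_{p\to\infty}\Big|\frac{k!}{n!\,\Lambda^r}\,\E\int_{Z_0}F_j(\alpha)-m_j(\chi,\omega)\Big|\leq\ve+C\big(v(\delta)+\delta+\Lambda^{-1}\big).
\end{equation}
Next apply Lemma \ref{rankone} to \eqref{onZ0} with $T_i=\Lambda R_i'+\delta R_i$. The terms containing $\delta$ change the expected integral of the main term by at most $C\delta\Lambda^r$. Using $\Xi_j'^\pm$, we obtain \eqref{left} with $\alpha_\psi$ in place of $\alpha$ and $m_j(\chi',\omega')$ in place of $m_j(\chi,\omega)$.

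Take expectations in \eqref{key}, divide by $\Lambda^r$, and use \eqref{right} and \eqref{left}. Letting $p\to\infty$, $\delta\to0$, $\Lambda\to\infty$ and $\ve\to0$, in this order, gives \eqref{morse}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\pi:W\to M$ be holomorphic and surjective, where $(W,\omega_W)$ has the support property and dimension $n+e$. For $t>0$ apply Lemma \ref{supportcase} on $W$, with $k+e$ in place of $k$, to
\[
\chi_t=\pi^*\chi+t\omega_W,\qquad\omega_t=\pi^*\omega+t^2\omega_W,
\]
and to the forms obtained in the same way from $(\chi',\omega')$. Any product of more than $n$ forms of type $(1,1)$ pulled back from $M$ vanishes. Hence, uniformly as $t\to0$,
\[
t^{-e}\chi_t^{k+e}\wedge\omega_t^{n-k}\longrightarrow\binom{k+e}{e}\,\omega_W^e\wedge\pi^*(\chi^k\wedge\omega^{n-k}).
\]

At a point where $\pi$ is a submersion, $\chi_t$ and $\omega_t$ are block diagonal for the $\omega_W$-orthogonal splitting into vertical and horizontal vectors. So $e$ eigenvalues of $\chi_t$ equal $1/t$, and the others tend to $\lambda$. The polynomial $s\mapsto t^eS_{k+e}(\lambda(\chi_t)-s)$ therefore tends to $s\mapsto S_k(\lambda-s)$. Its roots are real and bounded below, so $k$ of them tend to the G\aa rding eigenvalues of $\chi$ and the rest tend to $+\infty$. Where $S_k(\lambda)\neq0$, the two indices thus agree for small $t$.

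By dominated convergence and integration over the fibers, $t^{-e}m_j(\chi_t,\omega_t)$ tends to $m_j(\chi,\omega)$ times a positive constant. The constant is $\binom{k+e}{e}$ times the volume of a general fiber, and is the same for $(\chi',\omega')$. This proves \eqref{morse} on $M$.
\end{proof}

\section{The applications}

\begin{proof}[Proof of Corollary \ref{criterion}]
By continuity the hypothesis also holds for $\theta=\chi-\ve\omega$ if $\ve$ is small. By \eqref{morse} with $q=1$, every $\theta_u$ lies in $\Gamma^k_\omega$ at some point. Taking $\theta_u$ of constant trace, we see that $c_0=\int_M\theta\wedge\omega^{n-1}>0$.

We now use the Hahn--Banach argument of Lamari \cite{Lam}. Since $k\geq2$, the trace controls the norm on $\overline{\Gamma^k_\omega}$. So the $k$-positive currents $T$ with $\int T\wedge\omega^{n-1}=c_0$ form a compact convex set. Suppose that it is disjoint from the closed affine space of currents in $[\theta]$. Then a smooth form $\Omega$ separates the two strictly, and $dd^c\Omega=0$. After subtracting a multiple of $\omega^{n-1}$, we have $\int\theta\wedge\Omega=0$, while $\Omega$ is positive on the compact set. Testing on Dirac currents shows that $\Omega$ pairs positively with $\overline{\Gamma^k_\omega}\setminus\{0\}$ at every point.

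The operator $u\mapsto dd^cu\wedge\Omega$ is then elliptic of index zero, and its kernel consists of the constants. Its range is the set of top degree forms of integral zero. So we can solve $\theta_u\wedge\Omega=0$. This $\theta_u$ is nowhere in $\Gamma^k_\omega$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{phase}]
By continuity in $\vartheta$ we may assume $\sin\vartheta\neq0$. Let $N$ be a large multiple of $8$ and let $k=N/2$. The polynomial $\im(e^{\sqrt{-1}\vartheta}(1+\sqrt{-1}x)^N)$ has $N$ real roots, so it equals $\sin\vartheta\prod_{i=1}^N(1+a_ix)$ with $a_i$ real. Since $\binom N{k-j}/\binom Nk\to1$ for each fixed $j$,
\begin{equation}\label{window}
-\frac{\sin\vartheta}{\binom Nk}\,S_k(\lambda,a)\longrightarrow P(\lambda):=\im\Big(e^{-\sqrt{-1}\vartheta}\prod_j(1+\sqrt{-1}\lambda_j)\Big)
\end{equation}
coefficientwise as $N\to\infty$.

Let $E$ be an elliptic curve. If $W$ has the support property then so does $W\times E^N$, by the K\"unneth formula and the fact that a punctured elliptic curve is Stein. So $M\times E^N$ satisfies (S). Apply Theorem \ref{main} there to $\chi+\sum a_i\omega_{E_i}$ and $\omega+\sum\omega_{E_i}$, and to the analogous primed forms.

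It remains to compare the indices. Fix $\lambda^*$ with $P(\lambda^*)\neq0$ whose entries exceed all eigenvalues of both pairs. Let $\lambda$ be an eigenvalue vector with $P(\lambda)\neq0$. On the segment from $\lambda$ to $\lambda^*$ the phase has positive derivative. So $P$ has only simple zeros there, one for each crossing of $\vartheta+\pi\mathbb Z$. For large $N$, the polynomial $S_k(\cdot,a)$ has the same number of zeros on the segment, all simple. The G\aa rding eigenvalues are Lipschitz and nondecreasing along the segment, so the index drops by exactly one at each zero. Hence, for large $N$, the index of $(\lambda,a)$ equals the integer $j$ with $\vartheta-j\pi<\Theta<\vartheta-(j-1)\pi$, plus a constant depending only on $N$ and $\lambda^*$. Shift $q$ by this constant. Dominated convergence and \eqref{window} give the first assertion.

Suppose that $\Theta(\chi,\omega)=\Theta_0$, and let $\Theta_0-\pi<\vartheta<\Theta_0$. Then $m_0^\vartheta(\chi,\omega)>0$, and all other $m_j^\vartheta(\chi,\omega)$ vanish. The inequalities give
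\[
\cM_0^\vartheta(\chi',\omega')\geq-\cM_1^\vartheta(\chi,\omega)>0,\qquad\cM_{-1}^\vartheta(\chi',\omega')\geq-\cM_{-2}^\vartheta(\chi,\omega)=0 .
\]
Adding them, $m_0^\vartheta(\chi',\omega')>0$. Thus $\Theta(\chi',\omega')$ takes a value in $(\vartheta,\vartheta+\pi)$. Let $\vartheta$ tend to each end of its interval.
\end{proof}

\begin{proof}[Proof of Corollary \ref{quasi}]
After rescaling, extend $u$ periodically to the projective torus $\mathbb C^n/(\mathbb Z^n+\sqrt{-1}\,\mathbb Z^n)$. In the real case regard $u$ as a function of $\operatorname{Re}z$. Let $\omega$ be the standard flat form, $\chi$ the constant form with matrix $A$, and $\chi'$ the cohomologous form whose matrix is $A$ plus the Hessian of $u$.

At most one $m_j(\chi,\omega)$ is nonzero. So at least one of $\cM_{q-1}(\chi,\omega)$ and $\cM_{q+1}(\chi,\omega)$ equals $-\cM_q(\chi,\omega)$. In either case \eqref{morse} gives $\cM_q(\chi',\omega)\geq\cM_q(\chi,\omega)$, which is the assertion for the alternating sums. Adding the inequalities for $q$ and $q-1$ gives the assertion for $G_q$.
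\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} E. Bedford and B. A. Taylor, \emph{The Dirichlet problem for a complex Monge--Amp\`ere equation}, Invent. Math. \textbf{37} (1976), 1--44.

\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

\bibitem{Chen} G. Chen, \emph{The J-equation and the supercritical deformed Hermitian--Yang--Mills equation}, Invent. Math. \textbf{225} (2021), 529--602.

\bibitem{CNX} G. Chen, S. Nie and Y. Xu, \emph{A numerical criterion for complex Hessian type equations on projective manifolds}, arXiv:2608.03815.

\bibitem{CJY} T. C. Collins, A. Jacob and S.-T. Yau, \emph{$(1,1)$ forms with specified Lagrangian phase: a priori estimates and algebraic obstructions}, Camb. J. Math. \textbf{8} (2020), 407--452.

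\bibitem{CXY} T. C. Collins, D. Xie and S.-T. Yau, \emph{The deformed Hermitian--Yang--Mills equation in geometry and physics}, in Geometry and Physics, Vol. I, Oxford Univ. Press, 2018.

\bibitem{Davis} C. Davis, \emph{Eigenvalues of compressions}, Bull. Math. Soc. Sci. Math. Phys. R. P. Roumaine \textbf{3} (1959), 3--5.

\bibitem{Dem} J.-P. Demailly, \emph{Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie}, Ann. Inst. Fourier \textbf{35} (1985), no. 4, 189--229.

\bibitem{DK} S. Dinew and S. Ko\l odziej, \emph{Liouville and Calabi--Yau type theorems for complex Hessian equations}, Amer. J. Math. \textbf{139} (2017), 403--415.

\bibitem{FZ} D. Faraco and X. Zhong, \emph{Quasiconvex functions and Hessian equations}, Arch. Ration. Mech. Anal. \textbf{168} (2003), 245--252.

\bibitem{FLZZ} J. Fu, X. Li, D. Zhang and Z. Zhang, \emph{Nakai--Moishezon type criteria for Hessian type equations on compact K\"ahler manifolds}, arXiv:2609.40238.

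\bibitem{Garding} L. G\aa rding, \emph{An inequality for hyperbolic polynomials}, J. Math. Mech. \textbf{8} (1959), 957--965.

\bibitem{HMW} Z. Hou, X.-N. Ma and D. Wu, \emph{A second order estimate for complex Hessian equations on a compact K\"ahler manifold}, Math. Res. Lett. \textbf{17} (2010), 547--561.

\bibitem{Laeng} L. Laeng, \emph{Estimations spectrales asymptotiques en g\'eom\'etrie hermitienne}, thesis, Grenoble, 2002.

\bibitem{Lam} A. Lamari, \emph{Courants k\"ahl\'eriens et surfaces compactes}, Ann. Inst. Fourier \textbf{49} (1999), 263--285.

\bibitem{LMMQ} B. Liu, X. Ma, G. Marinescu and X. Qin, \emph{Strong transcendental holomorphic Morse inequality on compact K\"ahler manifolds}, arXiv:2612.11167.

\bibitem{MM} X. Ma and G. Marinescu, \emph{Holomorphic Morse inequalities and Bergman kernels}, Progr. Math. 254, Birkh\"auser, 2007.

\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. \textbf{60} (1954), 383--396.

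\bibitem{SZ} B. Shiffman and S. Zelditch, \emph{Distribution of zeros of random and quantum chaotic sections of positive line bundles}, Comm. Math. Phys. \textbf{200} (1999), 661--683.

\bibitem{Sun} W. Sun, \emph{On a class of fully nonlinear elliptic equations on closed Hermitian manifolds II: $L^\infty$ estimate}, Comm. Pure Appl. Math. \textbf{70} (2017), 172--199.

\bibitem{Sve} V. \v Sver\'ak, \emph{New examples of quasiconvex functions}, Arch. Rational Mech. Anal. \textbf{119} (1992), 293--300.

\bibitem{Sze} G. Sz\'ekelyhidi, \emph{Fully non-linear elliptic equations on compact Hermitian manifolds}, J. Differential Geom. \textbf{109} (2018), 337--378.

\bibitem{Tos} V. Tosatti, \emph{Transcendental Morse inequality on K\"ahler manifolds}, arXiv:2608.30153.

\bibitem{WN} D. Witt Nystr\"om, \emph{Duality between the pseudoeffective and the movable cone on a projective manifold}, J. Amer. Math. Soc. \textbf{32} (2019), 675--689.

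\end{thebibliography}

\end{document}
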